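\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ten}{\otimes}
\newcommand{\oten}{\mathbin{\overline{\otimes}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\LI}{L^\infty(G)}
\newcommand{\LT}{L^2(G)}
\newcommand{\nul}{\mathfrak{N}}

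\begin{document}

\title[Inner Fej\'er representations]{Inner Fej\'er representations and the Galois correspondence for locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a locally compact group $G$ act strictly outerly on a factor $N$. We prove that the Fourier means of any $x\in G\ltimes N$ lie in the weak*-closed $N$-bimodule generated by $x$, provided that $N$ is injective, or $N$ is a full $\mathrm{II}_1$ factor, or $G=\R$. Consequently, every von Neumann algebra between $N$ and $G\ltimes N$ is the crossed product by a closed subgroup. This answers the intermediate subfactor question of Boutonnet and Brothier for all groups acting on injective factors or full $\mathrm{II}_1$ factors, and for flows on all factors. When $N$ is injective and $G$ has the approximation property, we also classify the weak*-closed $N$-bimodules of $G\ltimes N$ by the closed ideals of $A(G)$.
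\end{abstract}

\maketitle

\section{Introduction}

Fej\'er's summation theorem recovers a bounded function $f$ on the circle as the weak* limit of its means $F_n*f$. Much of its usefulness comes from a second fact: each mean is an average of translates of $f$, so it stays inside every weak*-closed translation invariant subspace containing $f$. Together, the two facts show that such a subspace is spanned by the characters it contains.

Both facts have counterparts in the crossed product $M=G\ltimes N$ of a factor by an outer action of a discrete group, where each element has a Fourier series $x\sim\sum_s x_su_s$. The first holds when $G$ has the approximation property (AP) of Haagerup and Kraus \cite{HK}. In fact, Fej\'er representations characterize the AP, for locally compact groups by Crann and Neufang \cite{CN} and for discrete quantum groups by Crann, Kazemi and Neufang \cite{CKN}. The latter paper names Galois correspondences as the next application to pursue. These rest on the second fact, which here says that each term $x_su_s$ lies in the weak*-closed $N$-bimodule generated by $x$. It underlies the description of the algebras between $N$ and $M$ by subgroups \cite{Ch,ILP} and the description of bimodules by subsets \cite{CS}. For discrete quantum groups, the correspondence for intermediate subfactors is due to Izumi, Longo and Popa \cite{ILP} and Tomatsu \cite{To}.

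If $G$ is not discrete, elements of $M$ have no Fourier coefficients and $N$ is not the range of a normal conditional expectation. The appropriate form of outerness is then \emph{strict outerness}, $N'\cap M=\C1$ \cite{Va2}. Boutonnet and Brothier \cite{BB} raised the following question.
\begin{quote}
If $G$ acts strictly outerly on $N$, is every von Neumann algebra between $N$ and $G\ltimes N$ of the form $H\ltimes N$ for a closed subgroup $H$?
\end{quote}
For compact groups this follows from \cite{ILP}. For totally disconnected groups it was proved in \cite{BB} under additional hypotheses, and in general by Isono \cite{Is}. That setting provides compact open subgroups, which are absent already for $G=\R$.

In this paper we establish the second half of Fej\'er's theorem for non-discrete groups. Let $\delta$ be the dual coaction. For $\om\in M_*$ consider the \emph{Fourier mean}
\[
\Phi_\om=(\om\ten\id)\circ\delta:M\to VN(G)\subseteq M,\qquad \Phi_\om(au_s)=\om(au_s)\,u_s .
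\]
For $G=\Z$ and $N=\C$, these maps include Fej\'er's means. We show that, for a total set of states $\om$,
\begin{equation}\label{e:intro}
\Phi_\om(x)=w^*\text{-}\lim_i\sum_k z_{i,k}^*\,x\,z_{i,k},\qquad x\in M,
\end{equation}
with coefficients $z_{i,k}$ \emph{in $N$}, in each of the following cases (Theorem \ref{t:main}):
\begin{enumerate}
\item $N$ is injective and $G$ is arbitrary;
\item $N$ is a full $\mathrm{II}_1$ factor and $G$ is arbitrary;
\item $G=\R$ and $N$ is arbitrary.
\end{enumerate}
In all three cases the question has a positive answer (Theorem \ref{t:galois}). No approximation property is assumed, and every $G$ admits actions as in (1) \cite{Va2}. We do not settle the question for an arbitrary group acting on an arbitrary factor. We do reduce it to a Dixmier-type condition on $N\subseteq M$ (Theorem \ref{t:dixmier}).

Several ideas are borrowed. The proof of Theorem \ref{t:dixmier} uses an equivariant version of Petz's recovery map \cite{Pe}. In case (2), the spectral gap argument follows Jones \cite{Jo} and Marrakchi and Vaes \cite{MV}. In case (3), we combine the idea of Atkinson's recurrence theorem \cite{At} with the Poisson boundary approach of Das and Peterson \cite{DP} and Zhou \cite{Zh}. For the modular flow of a $\mathrm{III}_1$ factor, the Dixmier condition is not new: it follows from the solution of Connes' bicentralizer problem (see \cite{Zh}) together with \cite{Ma}.

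The paper is organized as follows. Section 2 collects what we need about standard forms and crossed products. Section 3 proves the representation \eqref{e:intro}. Section 4 applies it to intermediate subfactors and to bimodules.

\section{Preliminaries}

Throughout, groups are second countable and von Neumann algebras have separable preduals. We write $[S]$ for the weak*-closed linear span of $S$, and $\om_\xi=\la\,\cdot\,\xi,\xi\ra$.

\subsection{Standard forms}
Let $(A,\cL,J,\cP)$ be a standard form \cite{Ha1}. Every positive normal functional on $A$ equals $\om_\Om$ for a unique $\Om\in\cP$, and
\begin{equation}\label{e:PS}
\|\Om-\Om'\|^2\le\|\om_\Om-\om_{\Om'}\|,\qquad \Om,\Om'\in\cP.
\end{equation}
Every $J$-fixed vector is a difference of two vectors of $\cP$ with orthogonal supports.

\begin{lem}\label{l:column}
Let $(\xi_k)$ be a square-summable sequence in $\cL$, and let $\Om\in\cP$ satisfy $\om_\Om=\sum_k\om_{J\xi_k}$ on $A$. There are $c_k\in A$ such that $c_k\Om=\xi_k$ and $\sum_kc_k^*c_k$ is the support projection of $\om_\Om$.
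\end{lem}

\begin{proof}
For $y\in A$ we have $\|JyJ\Om\|^2=\om_\Om(y^*y)=\sum_k\|JyJ\xi_k\|^2$. Hence $JyJ\Om\mapsto(JyJ\xi_k)_k$ extends to a partial isometry $\cL\to\cL\ten\ell^2$ with initial space $\overline{A'\Om}$. Its entries $c_k$ commute with $A'$.
\end{proof}

The standard form of $A\oten\cB(\ell^2)$ lives on the square-summable matrices over $\cL$. We call $P\in\cB(\cL)$ \emph{completely positive} if, applied entrywise, it preserves the positive cone of this standard form. Such an operator commutes with $J$. The canonical implementation of an automorphism is an example. The next lemma is a version of the Beurling--Deny inequality (cf.\ \cite{Ci}).

\begin{lem}\label{l:abs}
Let $P$ be a completely positive contraction, let $\sum_{k\ge1}\|\xi_k\|^2=1$, and let $\Om\in\cP$ satisfy $\om_\Om=\sum_k\om_{\xi_k}$. Then
\[
1-\la P\Om,\Om\ra\le2\Big(1-\mathrm{Re}\sum_k\la P\xi_k,\xi_k\ra\Big).
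\]
\end{lem}

\begin{proof}
The matrix $X=\sum_{k\ge1}(\xi_k\ten e_{0k}+J\xi_k\ten e_{k0})$ is fixed by the modular conjugation. Write $X=X_+-X_-$ with $X_\pm$ in the cone and orthogonally supported. Then $|X|=X_++X_-$ is the vector of the cone representing $\om_X$. This functional is block diagonal with respect to $1\ten e_{00}$, and its corner is $\sum_k\om_{\xi_k}$. So $|X|=\Om\ten e_{00}+Y$, where $Y$ is a unit vector in the complementary diagonal block. Since $\la PX_\pm,X_\mp\ra\ge0$,
\[
\la P\Om,\Om\ra+1\ge\la P|X|,|X|\ra\ge\la PX,X\ra=2\,\mathrm{Re}\sum_k\la P\xi_k,\xi_k\ra.\qedhere
\]
\end{proof}

\subsection{Actions and crossed products}
Let $\al$ be a continuous action of a locally compact group $G$ on a factor $N$. Let $N$ act standardly on $\cH$, with conjugation $J_N$, and let $U_s$ be the canonical implementation of $\al_s$. The crossed product $M=G\ltimes N$ is generated on $\cK=L^2(G,\cH)$ by
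\[
(a\xi)(t)=a\,\xi(t),\qquad(u_s\xi)(t)=U_s\,\xi(s^{-1}t),\qquad a\in N,\ s\in G.
\]
By \cite{Ha2} this representation is standard, and its conjugation $J$ satisfies
\begin{equation}\label{e:J}
(JaJ\xi)(t)=J_N\al_t(a)J_N\,\xi(t),\qquad a\in N.
\end{equation}
In particular, the operator $P_f$ of multiplication by $f\in\LI$ commutes with $N$ and $JNJ$. We identify $VN(G)$ with $\{u_s\}''\subseteq M$ via $\lambda_s\mapsto u_s$.

Define unitaries on $\cK\ten\LT=L^2(G\times G,\cH)=L^2(G,\cK)$ by
\[
(W\zeta)(t,s)=\zeta(t,t^{-1}s),\qquad(V\zeta)(\cdot,s)=u_s\,\zeta(\cdot,s).
\]
Then $V\in M\oten\LI$, and $W$ commutes with $JNJ\ten1$. The dual coaction $\delta:M\to M\oten VN(G)$ is
\[
\delta(x)=W(x\ten1)W^*,\qquad \delta(au_s)=au_s\ten\lambda_s .
\]
For $f\in A(G)$ put $f\cdot x=(\id\ten f)\delta(x)$. The homomorphism $\pi=V^*\delta(\cdot)V$ sends $a\in N$ to the function $s\mapsto\al_s^{-1}(a)$, and $u_s$ to $1\ten\lambda_s$. Hence
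\begin{equation}\label{e:pi}
\pi(M)\subseteq N\oten\cB(\LT),\qquad[\pi(N)(1\ten\LI)]=N\oten\LI.
\end{equation}

\begin{lem}\label{l:cone}
If $f\in A(G)$ is positive definite, then $P_f$ is completely positive on $\cK$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the GNS map of a dual weight and $\nabla$ its modular operator. By their construction in \cite{Ha2}, $\nabla^{it}$ commutes with $P_f$, and $P_f\Lambda(y)=\Lambda(f\cdot y)$ for $y$ in the domain of $\Lambda$. The cone is the closure of the vectors $\nabla^{1/4}\Lambda(y)$ with $y\ge0$. Since $y\mapsto f\cdot y$ is positive, $P_f$ preserves the cone. Now apply this to the action $\al\ten\id$ on $N\oten\cB(\ell^2)$.
\end{proof}

\subsection{Inner maps}
An \emph{inner map} on $M$ is a map of the form
\[
T(x)=\sum_kz_k^*xz_k,\qquad z_k\in N,\quad\sum_kz_k^*z_k=1.
\]
Inner maps are normal, unital and completely positive, and $T(x)\in[NxN]$. They are closed under compositions and convex combinations.

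\begin{defn}
The action $\al$ has the \emph{inner Fej\'er property} if $\Phi_\om(x)\in[NxN]$ for all $x\in M$ and $\om\in M_*$. It satisfies \emph{condition} (D) if there is a net $(T_i)$ of inner maps such that $\|\psi\circ T_i\|\to0$ for every $\psi\in M_*$ with $\psi(1)=0$.
\end{defn}

The map $\om\mapsto\Phi_\om(x)$ is linear and bounded. So it suffices to verify the inner Fej\'er property for a set of functionals $\om$ that separates the points of $M$.

\section{Fej\'er representations}

We first derive the inner Fej\'er property from condition (D). We then verify (D) for injective factors and for flows, and treat full factors directly.

\subsection{The Dixmier condition}
Condition (D) says that inner maps can erase all information from a normal state. To obtain $\Phi_\om$, the information carried by $VN(G)$ must be restored. We do this by following $T_i$ with a recovery map whose coefficients lie in $M$, and then using $\pi$ to bring the coefficients back into $N$.

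Put
\[
\gamma(x)=V(x\ten1)V^*\in M\oten\LI,\qquad\Theta(x)=W^*\gamma(x)W .
\]
Then $\Theta$ is a faithful normal representation of $M$ on $\cK\ten\LT$. A direct computation gives
\begin{equation}\label{e:Theta}
(\Theta(au_h)\zeta)(t,r)=\al_{tr}(a)\,U_{trhr^{-1}t^{-1}}\,\zeta(trh^{-1}r^{-1},\,rh).
\end{equation}

\begin{thm}\label{t:dixmier}
Suppose that $\al$ satisfies {\rm(D)}. Let $\xi_0\in\cK$ and $\eta\in\LT$ be unit vectors, and put $\om=\om_{\xi_0\ten\eta}\circ\Theta$. There are inner maps $T_i'$ such that
\[
\|\psi\circ T_i'-\psi\circ\Phi_\om\|\to0,\qquad\psi\in M_*.
\]
Consequently, $\al$ has the inner Fej\'er property.
\end{thm}

\begin{proof}
Let $T_i(x)=\sum_kz_{i,k}^*xz_{i,k}$ be a net as in (D). Put $\mu_i=\om_{J\xi_0}\circ T_i$, and let $\Om_i$ be the vector of the positive cone representing $\mu_i$. By (D),
\begin{equation}\label{e:mix}
\|\psi\circ T_i-\psi(1)\mu_i\|\to0,\qquad\psi\in M_*.
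\end{equation}
Apply Lemma \ref{l:column} to the vectors $Jz_{i,k}J\xi_0$, and adjoin the projection $c_{i,0}$ complementary to the support of $\mu_i$. We obtain $c_{i,j}\in M$, $j\ge0$, with
\begin{equation}\label{e:c}
\sum_{j\ge0}c_{i,j}^*c_{i,j}=1,\qquad c_{i,0}\Om_i=0,\qquad c_{i,j}\Om_i=Jz_{i,j}J\xi_0\quad(j\ge1).
\end{equation}

\emph{Step 1: the vectors $\Om_i$ concentrate at the identity of $G$.} Let $\eta'\in\LT$ be a unit vector, put $f(t)=\la\lambda_t\eta',\eta'\ra$, and let $\varepsilon>0$. Choose a unit vector $\xi\in\cK$, supported near $e$, with $\mathrm{Re}\la P_f\xi,\xi\ra>1-\varepsilon$. Let $\Om_i'$ be the vector of the cone representing $\om_\xi\circ T_i=\sum_k\om_{z_{i,k}\xi}$. Since $P_f$ commutes with $N$,
\[
\sum_k\la P_fz_{i,k}\xi,z_{i,k}\xi\ra=\la P_f\xi,\xi\ra .
\]
Lemmas \ref{l:abs} and \ref{l:cone} give $\la P_f\Om_i',\Om_i'\ra>1-2\varepsilon$. By \eqref{e:PS} and \eqref{e:mix}, $\|\Om_i-\Om_i'\|\to0$. As $\varepsilon$ was arbitrary,
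\[
\la W(\Om_i\ten\eta'),\Om_i\ten\eta'\ra=\la P_f\Om_i,\Om_i\ra\to1 .
\]
Thus $\|W^*(\Om_i\ten\eta')-\Om_i\ten\eta'\|\to0$. Now $\delta(c_{i,j})=W(c_{i,j}\ten1)W^*$, and $W$ commutes with $JNJ\ten1$. So \eqref{e:c} yields, with $z_{i,0}=0$,
\begin{equation}\label{e:recover}
\sum_{j\ge0}\big\|\delta(c_{i,j})(\Om_i\ten\eta')-(Jz_{i,j}J\ten1)W(\xi_0\ten\eta')\big\|^2\to0,\qquad\eta'\in\LT .
\end{equation}

\emph{Step 2: the inner maps.} Define
\[
T_i'(x)=\sum_{j,k}(\id\ten\om_\eta)\big(\pi(c_{i,j}z_{i,k})^*(x\ten1)\,\pi(c_{i,j}z_{i,k})\big).
\]
Let $(\eta_l)$ be an orthonormal basis of $\LT$. By \eqref{e:pi}, the slices of $\pi(c_{i,j}z_{i,k})$ by the functionals $\la\,\cdot\,\eta,\eta_l\ra$ belong to $N$. These slices are the coefficients of $T_i'$, and $T_i'(1)=1$. So $T_i'$ is an inner map.

Fix a unit vector $\xi\in\cK$. Put $\Xi=V(\xi\ten\eta)$, so that $\Xi(r)=\eta(r)u_r\xi$. Since $\delta(z)=z\ten1$ for $z\in N$,
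\begin{equation}\label{e:Y}
\om_\xi(T_i'(x))=\om_\Xi\big((T_i\ten\id)(Y_i(x))\big),\qquad Y_i(x)=\sum_j\delta(c_{i,j})^*\gamma(x)\delta(c_{i,j}).
\end{equation}
Here $Y_i(x)\in M\oten\cB(\LT)$ and $\|Y_i(x)\|\le\|x\|$.

\emph{Step 3: passage to the limit.} Let $\rho$ be the restriction of $\om_\Xi$ to $1\ten\cB(\LT)$. Elementary tensors are total in the predual of $M\oten\cB(\LT)$, so \eqref{e:mix} gives
\[
\|\om_\Xi\circ(T_i\ten\id)-\mu_i\ten\rho\|\to0 .
\]
Write $\rho=\sum_n\om_{\eta'_n}$. Then
\[
(\mu_i\ten\rho)(Y_i(x))=\sum_{n,j}\big\la\gamma(x)\delta(c_{i,j})(\Om_i\ten\eta'_n),\,\delta(c_{i,j})(\Om_i\ten\eta'_n)\big\ra .
\]
We insert \eqref{e:recover}. The operators $Jz_{i,j}J\ten1$ commute with $\gamma(x)$ and form an isometric column, so they drop out. Together with \eqref{e:Y}, this gives
\[
\om_\xi(T_i'(x))\to(\om_{\xi_0}\ten\rho)(\Theta(x)),\qquad\text{uniformly for }\|x\|\le1 .
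\]

\emph{Step 4: identification of the limit.} Let $x=au_h$. By \eqref{e:Theta}, $\Theta(x)$ acts in the second variable by the shift $r\mapsto rh$. Hence $(\om_{\xi_0}\ten\rho)(\Theta(x))$ is given by the same integral as $\om(x)=\om_{\xi_0\ten\eta}(\Theta(x))$, except that the factor $\eta(rh)\overline{\eta(r)}$ is replaced by
\[
\la\Xi(rh),\Xi(r)\ra=\eta(rh)\overline{\eta(r)}\,\la u_h\xi,\xi\ra .
\]
Therefore $(\om_{\xi_0}\ten\rho)(\Theta(x))=\om(x)\,\om_\xi(u_h)=\om_\xi(\Phi_\om(x))$. By normality, the two outer terms agree for all $x\in M$. Vector states span $M_*$, so the first assertion follows.

In particular, $\Phi_\om(x)\in[NxN]$. Since $\Theta$ is faithful, polarization in $\xi_0$ and $\eta$ shows that the states $\om_{\xi_0\ten\eta}\circ\Theta$ separate the points of $M$. This proves the second assertion.
\end{proof}

\subsection{Injective factors and flows}

\begin{prop}\label{p:inj}
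Every strictly outer action on an injective factor satisfies {\rm(D)}.
\end{prop}

\begin{proof}
By Connes' theorem \cite{Co}, $N$ is generated by an increasing sequence of finite-dimensional $*$-subalgebras $N_n$. Averaging over a finite group of unitaries generating $N_n$ gives an inner map $T_n$ with range in $N_n'\cap M$. For $x\in M$, every weak* cluster point of $(T_n(x))$ lies in $N'\cap M=\C1$. So $\psi\circ T_n\to0$ weakly whenever $\psi(1)=0$. Mazur's theorem, applied to finite tuples of such $\psi$, gives the required net of convex combinations.
\end{proof}

For flows, we construct an inner map whose fixed points commute with $N$. Informally, it induces a random walk on the dual line which has no drift, and is therefore recurrent.

\begin{prop}\label{p:flow}
For every action of $\R$ on a factor $N$, there is an inner map on $M$ whose set of fixed points is $N'\cap M$. Hence every strictly outer flow satisfies {\rm(D)}.
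\end{prop}

\begin{proof}
\emph{Step 1: the map $T$.} Write $U_t=e^{itD}$. Choose a countable weak*-dense set $\mathcal A\subseteq N$ of elements $a$ for which $t\mapsto\al_t(a)$ is norm differentiable. The domain of $D$ is invariant under $\mathcal A$ and $J_N$. We can therefore choose $J_N$-fixed vectors $\zeta_k$ in this domain whose linear span is dense in $\cH$ and invariant under $\mathcal A$. After rescaling them,
\[
\sum_k\|\zeta_k\|^2=1,\qquad\sum_k\|D\zeta_k\|^2<\infty .
\]
The state $\varphi=\sum_k\om_{\zeta_k}$ on $N$ is faithful. Let $\Om$ be the vector of the cone of $N$ representing it. By Lemma \ref{l:column}, there are $z_k\in N$ with $z_k\Om=\zeta_k$ and $\sum_kz_k^*z_k=1$. Let $T(x)=\sum_kz_k^*xz_k$. Then $\varphi\circ T=\varphi$ on $N$.

Suppose that $x\in M$ commutes with every $z_k$. For $a\in\mathcal A$, the element $az_k$ is a finite linear combination of the $z_l$, because $\Om$ is separating. So $[x,a]z_k=0$ for all $k$. The ranges of the $z_k$ span a dense subspace, and hence $x\in N'\cap M$.

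If $T(x)=x$, then
\begin{equation}\label{e:g}
g:=\sum_k[x,z_k]^*[x,z_k]=T(x^*x)-x^*x,\qquad\text{so}\qquad\sum_{j<n}T^j(g)\le\|x\|^2\quad(n\ge1).
\end{equation}
We must show that $g=0$. When $x\in N$ this follows from $\varphi(g)=0$. Thus the only fixed points of $T$ in $N$ are the scalars.

\emph{Step 2: absence of drift.} Let $z,z':\cH\to\cH\ten\ell^2$ be the isometries with entries $z_k$ and $J_Nz_kJ_N$. Both send $\Om$ to $\zeta=(\zeta_k)_k$. Put
\[
S_t=z^*(U_t\ten1)z'U_t^*=\sum_kz_k^*\,J_N\al_t(z_k)J_N .
\]
These are contractions depending strongly continuously on $t$. We have $S_0(a\Om)=T(a)\Om$ for $a\in N$. By Step 1, the mean ergodic projection of $S_0$ therefore has range $\C\Om$. So $(1-S_0)\cH$ is dense in $\Om^\perp$.

Lemma \ref{l:abs} gives $\|U_t\Om-\Om\|^2\le2\sum_k\|U_t\zeta_k-\zeta_k\|^2=O(t^2)$, so $\Om$ is in the domain of $D$. With $\Om_t=U_t\Om$, we obtain
\[
S_t\Om_t-\Om_t=z^*(U_t\ten1)\zeta-U_t\Om=tv+o(t),\qquad v=i\big(z^*(D\ten1)\zeta-D\Om\big).
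\]
If $\xi$ is a $J_N$-fixed vector in the domain of $D$, then $\la U_t\xi,\xi\ra$ is real, and so $\la D\xi,\xi\ra=0$. Hence $\la v,\Om\ra=0$.

Given $\varepsilon>0$, choose $b\in\cH$ with $\|v-(1-S_0)b\|<\varepsilon$. The same inequality holds with $S_t$ in place of $S_0$ for small $t$. Telescoping gives, for such $t$ and all $j$,
\[
\|S_t^j\Om_t-\Om_t\|\le|t|\,(2\|b\|+j\varepsilon)+j\,o(t).
\]
Thus, for each $R>0$, $S_t^j\Om\to\Om$ as $n\to\infty$, uniformly in $j\le n$ and $|t|\le R/n$. Since the $S_t$ are contractions, it follows that
\begin{equation}\label{e:drift}
\sup\{\|(S_t^*)^j\Om-\Om\|: j\le n,\ |t|\le R/n\}\to0 .
\end{equation}

\emph{Step 3: recurrence.} On $\cK=L^2(\R,\cH)$ consider $S=\sum_kz_k^*Jz_kJ$. By \eqref{e:J}, it acts as $S_t$ on the fibre over $t$. The column $(Jz_kJ)_k$ is an isometry with entries in $M'$, so its range projection commutes with $M\ten1$. It follows that $SyS^*\le T(y)$ for $y\in M_+$. By induction, $S^jg(S^*)^j\le T^j(g)$. With \eqref{e:g}, this gives
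\begin{equation}\label{e:green}
\sum_{j<n}\|g^{1/2}(S^*)^j\xi\|^2\le\|x\|^2\|\xi\|^2,\qquad\xi\in\cK .
\end{equation}

Let $h\in C_c(\R)$, and let $C_h$ be convolution by $h$ on $\cK$. Then $C_h\in M'$ and $\|C_h\|\le\|h\|_1$. Take $\xi_n=\Om\ten\frac nR1_{[0,R/n]}$, so that $\|\xi_n\|^2=n/R$. By \eqref{e:drift},
\[
C_h(S^*)^j\xi_n=\frac nR\int_0^{R/n}(S_t^*)^j\Om\ten h(\cdot-t)\,dt\longrightarrow\Om\ten h,
\]
uniformly in $j<n$. Apply \eqref{e:green} to $\xi_n$, divide by $n$, and let $n\to\infty$. We get
\[
\|g^{1/2}(\Om\ten h)\|^2\le\|h\|_1^2\,\|x\|^2/R .
\]
As $R$ is arbitrary, $g(\Om\ten h)=0$ for all $h$. By \eqref{e:J}, the vectors $JaJ(\Om\ten h)$ with $a\in N$ are total in $\cK$. Hence $g=0$, and $x\in N'\cap M$ by Step 1. Conversely, $T$ clearly fixes $N'\cap M$.

Finally, suppose that $N'\cap M=\C1$. By the Hahn--Banach theorem, the functionals $\psi\circ T-\psi$ are dense in $\{\psi\in M_*:\psi(1)=0\}$. So the inner maps $\frac1n\sum_{j<n}T^j$ satisfy (D).
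\end{proof}

\subsection{Full factors}
Let $N$ be a full $\mathrm{II}_1$ factor with trace $\tau$, let $\cH=L^2(N,\tau)$, and let $q$ be the projection onto $\C1\subseteq\cH$. We assume only that $\al$ is outer, that is, $\al_t$ is not inner for $t\ne e$.

By \cite[Theorem 2.1]{Co}, there are $\kappa>0$ and a finite set $F$ of unitaries in $N$ such that
\begin{equation}\label{e:gap}
\|\xi-q\xi\|\le\kappa\max_{w\in F}\|w\xi-\xi w\|,\qquad\xi\in\cH .
\end{equation}
Let $\nu$ be a symmetric probability measure on a countable set of unitaries that contains $F$ and generates $N$. We require that every point has positive mass and that $\nu(1)\ge\frac12$. Put
\[
S_t\xi=\int w^*\xi\,\al_t(w)\,d\nu(w),\qquad r(t)=\|S_t\|,\qquad A_n=\int_{C_0}r(t)^n\,dt,
\]
where $C_0$ is a fixed compact neighbourhood of $e$. Then $0\le S_t\le1$, and $S_t^n$ is given by the same formula with the convolution power $\nu^{*n}$.

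\begin{lem}\label{l:ratio}
For every $f\in C_c(G)$, we have $A_n^{-1}\int f(t)S_t^n\,dt\to f(e)q$ in norm. The convergence is uniform on bounded equicontinuous families with a common compact support.
\end{lem}

\begin{proof}
Suppose that $t_n\to t$ in $G$, and that $\xi_n$ are unit vectors with $\la S_{t_n}\xi_n,\xi_n\ra\to1$. We claim that $t=e$ and $\|\xi_n-q\xi_n\|\to0$.

For $w$ in the support of $\nu$ we have $\|w\xi_n-\xi_n\al_{t_n}(w)\|\to0$. By \eqref{e:PS}, $|\xi_n^*|$ asymptotically commutes with $w$, so $|\xi_n^*|\to1$ by \eqref{e:gap}. Hence $\|\xi_n-v_n\|\to0$ for some unitaries $v_n$, and $v_n^*wv_n\to\al_t(w)$ in $\cH$. Then $v_nv_m^*$ asymptotically commutes with $F$ as $n,m\to\infty$. By \eqref{e:gap}, the sequence $(v_n)$ is Cauchy modulo scalars. After multiplying by scalars, it converges in $\cH$ to a unitary $v$ with $\al_t=\mathrm{Ad}\,v^*$. So $t=e$ and $v$ is a scalar, which proves the claim.

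Fix a compact set $C\supseteq C_0$, a neighbourhood $O\subseteq C_0$ of $e$, and $0<\varepsilon<\frac12$. By the claim, there is $r_0<1$ with the following property. If $t\in C$ and the spectral subspace of $S_t$ for $(r_0,1]$ is non-zero, then $t\in O$ and all its unit vectors are within $\varepsilon$ of $\C1$. Such a subspace is one-dimensional. Therefore
\[
\|S_t^n-r(t)^nq\|\le\varepsilon\,r(t)^n+2r_0^n\quad(t\in C),\qquad r(t)\le r_0\quad(t\in C\setminus O).
\]
Since $r(t)\ge\la S_t1,1\ra\to1$ as $t\to e$, we have $r_0^n=o(A_n)$. The lemma follows.
\end{proof}

\begin{prop}\label{p:full}
Every outer action on a full $\mathrm{II}_1$ factor has the inner Fej\'er property.
\end{prop}

\begin{proof}
Fix $f\in C_c(G)$ with $\|f\|_2=1$, and let $\om=\om_{1\ten f}$. Then $\om(au_h)=\tau(a)\phi(h)$, where $\phi(h)=\la\lambda_hf,f\ra$. Define
\[
z_n(w)=A_n^{-1/2}\int f(s)\al_s(w)\,ds\in N,\qquad T_n(x)=\int z_n(w)^*\,x\,z_n(w)\,d\nu^{*n}(w).
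\]
Then $T_n(x)\in[NxN]$. We have $T_n(au_h)=K_{n,h}(a)u_h$, where a change of variables gives
\[
K_{n,h}=A_n^{-1}\iint\overline{f(s)}\,f(h^{-1}st)\,U_sS_t^nU_s^*\,dt\,ds\in\cB(\cH).
\]
By Lemma \ref{l:ratio}, $K_{n,h}\to\phi(h)q$ in norm, uniformly for $h$ in compact sets.

For $k\in C_c(G)$ write $u(k)=\int k(s)u_s\,ds$. For $k,k_1,k_2\in C_c(G)$, $a\in N$ and $x\in M$,
\[
\big\la T_n(xu(k))(1\ten k_1),\,a\ten k_2\big\ra=\int\big\la K_{n,h}\big((x(1\ten k))(h)\big),a\big\ra\,\la\lambda_hk_1,k_2\ra\,dh .
\]
Indeed, both sides are normal in $x$, and they agree for $x\in Nu_s$. The same formula holds for $\Phi_\om$, with $\phi(h)q$ in place of $K_{n,h}$. The integral extends over a compact set, so
\begin{equation}\label{e:weak}
\big\la(T_n-\Phi_\om)(xu(k))(1\ten k_1),\,a\ten k_2\big\ra\to0 .
\end{equation}

The maps $T_n$ need not be uniformly bounded, so we truncate them. The elements $b_n=T_n(1)=K_{n,e}(1)$ satisfy $\|b_n-1\|_2\to0$. Let $p_n=1_{[0,2]}(b_n)$. Then
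\[
\tau(b_n(1-p_n))\le2\|b_n-1\|_2^2\to0 .
\]
Hence $\int\|z_n(w)(1-p_n)\xi\|^2\,d\nu^{*n}(w)\to0$ for vectors $\xi=a\ten k$, while $\int\|z_n(w)\xi\|^2\,d\nu^{*n}(w)$ stays bounded. So \eqref{e:weak} remains true for the maps $p_nT_n(\cdot)p_n$, which have norm at most $2$.

Let $\Phi$ be a point-weak* cluster point of these maps. It is unital and completely positive, and $\Phi(x)\in[NxN]$. The functionals $\la\,\cdot\,(1\ten k_1),a\ten k_2\ra$ separate the points of $M$, so
\[
\Phi(xu(k))=\Phi_\om(xu(k)),\qquad x\in M,\ k\in C_c(G).
\]
Let $k$ run through an approximate identity of probability densities, and put $d=1-u(k)$. Then $\Phi(d^*d)=\Phi_\om(d^*d)\to0$ weak*. By the Cauchy--Schwarz inequality, both $\Phi(xd)$ and $\Phi_\om(xd)$ tend to $0$ weak*. Therefore $\Phi=\Phi_\om$.

Thus $\Phi_\om(x)\in[NxN]$ for all $x\in M$. Replacing $x$ by $b^*x$ with $b\in N$, and polarizing in $f$, we get the same for the functionals $\la\,\cdot\,(1\ten f),b\ten f'\ra$. These separate the points of $M$.
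\end{proof}

Theorem \ref{t:dixmier} and Propositions \ref{p:inj}, \ref{p:flow} and \ref{p:full} give the main result.

\begin{thm}\label{t:main}
Let $\al$ be a strictly outer action of a locally compact group $G$ on a factor $N$. Suppose that $N$ is injective, or $N$ is a full $\mathrm{II}_1$ factor, or $G=\R$. Then
\[
(\om\ten\id)\delta(x)\in[NxN],\qquad x\in G\ltimes N,\ \om\in(G\ltimes N)_* .
\]
\end{thm}

\section{Applications}

\subsection{Intermediate subfactors}

\begin{thm}\label{t:galois}
Suppose that $\al$ has the inner Fej\'er property, as it does in each case of Theorem \ref{t:main}. Then
\[
H\longmapsto H\ltimes N=(N\cup\{u_h:h\in H\})''
\]
is a bijection from the closed subgroups of $G$ onto the von Neumann algebras $P$ with $N\subseteq P\subseteq G\ltimes N$. Its inverse is $P\mapsto\{s\in G:u_s\in P\}$.
\end{thm}

\begin{proof}
Let $P$ be an intermediate von Neumann algebra, and put $Q=P\cap VN(G)$. By the inner Fej\'er property, $\Phi_\om(P)\subseteq Q$ for all $\om\in M_*$. The slice map theorem gives
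\[
\delta(P)\subseteq M\oten Q .
\]
On $VN(G)$, the map $\Phi_\om$ is multiplication by $\om|_{VN(G)}\in A(G)$. So $Q$ is an $A(G)$-invariant von Neumann subalgebra of $VN(G)$. By the theorem of Takesaki and Tatsuuma \cite{TT}, $Q=\{u_h:h\in H\}''$ for a closed subgroup $H$. Thus $P_0:=H\ltimes N$ is contained in $P$.

Let $x\in P$. Since $V\in M\oten\LI$, we have $\pi(x)=V^*\delta(x)V\in M\oten(Q\vee\LI)$. By \eqref{e:pi}, it follows that
\[
\pi(x)\in N\oten(Q\vee\LI)=\pi(P_0)\vee(1\ten\LI).
\]
Conjugating by $V$ gives $\delta(x)\in\delta(P_0)\vee(1\ten\LI)$. This algebra is the crossed product of $P_0$ by the coaction $\delta|_{P_0}$. Its dual action is implemented by the right regular representation on the second leg, and has fixed point algebra $\delta(P_0)$ \cite[Theorem 2.7]{Va1}. As $\delta(x)\in M\oten VN(G)$ is fixed, $x\in P_0$. Hence $P=H\ltimes N$.

Finally, let $H$ be any closed subgroup. Then $\delta(H\ltimes N)\subseteq M\oten\lambda(H)''$. If $u_s\in H\ltimes N$, then $\lambda_s\in\lambda(H)''$, and so $s\in H$.
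\end{proof}

The modular flow $\sigma$ of a factor of type $\mathrm{III}_1$ is strictly outer, by the relative commutant theorem of Connes and Takesaki \cite{CT}. This gives the following special case.

\begin{cor}
Let $N$ be a factor of type $\mathrm{III}_1$. The only von Neumann algebras strictly between $N$ and its core $\R\ltimes_\sigma N$ are the algebras $t\Z\ltimes_\sigma N$ with $t>0$.
\end{cor}

\subsection{Structure of $N$-bimodules in $G\ltimes N$}
For a closed ideal $I\subseteq A(G)$, let $I^\perp\subseteq VN(G)$ be its annihilator, and put
\[
\nul(I)=\{x\in M: f\cdot x=0\ \text{for all }f\in I\}.
\]
This is a weak*-closed $N$-bimodule. We use three known results.
\begin{itemize}
\item If $G$ has the AP, then $x\in[A(G)\cdot x]$ for every $x\in M$ \cite{HK,CN}.
\item If $N$ is injective, $B\subseteq\cB(\LT)$ is a weak*-closed subspace, and all slices of $y\in N\oten\cB(\LT)$ by $N_*$ lie in $B$, then $y\in[N\ten B]$ \cite{Kr}.
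\item Extend the action of $A(G)$ on $VN(G)$ to $\cB(\LT)$ by normal $\LI$-bimodule maps. Then an operator annihilated by $I$ belongs to $[\LI I^\perp\LI]$ \cite[Theorem 3.2]{AKT}.
\end{itemize}

\begin{thm}\label{t:bim}
Let $G$ have the AP and act strictly outerly on an injective factor $N$. Then $I\mapsto\nul(I)$ is a bijection from the closed ideals of $A(G)$ onto the weak*-closed $N$-bimodules of $G\ltimes N$. Moreover,
\[
\nul(I)=[N I^\perp],\qquad\nul(I)\cap VN(G)=I^\perp .
\]
\end{thm}

\begin{proof}
Put $Y=[NI^\perp]$. This space is $A(G)$-invariant and contained in $\nul(I)$. Let $x\in\nul(I)$. The slices of $\pi(x)$ by $N_*$ are annihilated by $I$. By the second and third results above, and by \eqref{e:pi},
\[
\pi(x)\in[N\ten\LI I^\perp\LI]\subseteq[(1\ten\LI)\,\pi(Y)\,(1\ten\LI)].
\]
Conjugating by $V$ gives $\delta(x)\in[(1\ten\LI)\,\delta(Y)\,(1\ten\LI)]$. Slicing the second leg shows that $A(G)\cdot x\subseteq Y$, so $x\in Y$ by the AP. Thus $\nul(I)=Y$.

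If $x\in\nul(I)\cap VN(G)$, then $A(G)\cdot x\subseteq I^\perp$, and so $x\in I^\perp$ by the AP. This proves the second formula, and hence the injectivity of $I\mapsto\nul(I)$.

Now let $X$ be a weak*-closed $N$-bimodule. By Theorem \ref{t:main}, $\Phi_\om(X)\subseteq X\cap VN(G)$ for all $\om\in M_*$. In particular, $X\cap VN(G)$ is $A(G)$-invariant, so it equals $I^\perp$ for a closed ideal $I$. For $x\in X$, $f\in I$ and $\om\in M_*$,
\[
\om(f\cdot x)=\la\Phi_\om(x),f\ra=0 .
\]
Hence $X\subseteq\nul(I)=[NI^\perp]\subseteq X$.
\end{proof}

\begin{remark}
The last paragraph of the proof gives $[NI^\perp]\subseteq X\subseteq\nul(I)$ for every action with the inner Fej\'er property, without the AP. Suppose that $s$ lies in the support of some $x\in X$, meaning that $f\cdot x=0$ forces $f(s)=0$. Then $u_s\in I^\perp\subseteq X$. This is the analogue of Beurling's theorem that a weak*-closed translation invariant subspace contains every character in the spectrum of any of its elements.
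\end{remark}

\end{document}
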